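\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Def}{Definition}[section]
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Teo}[Def]{Theorem}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\kk}{\Bbbk}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathfrak m}
\newcommand{\n}{\mathbf{n}}

\title{Maximal rank for planar schemes of any multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

How many conditions do singular points in general position impose on
the plane curves of a given degree? For ordinary multiple points this
has been studied extensively, above all with the Horace method
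\cite{hir}, \cite{ah}. Much less is known when infinitely near points
are allowed, because they cannot be moved independently of each other.
Exact answers have so far been confined to special classes, such as
singularities of multiplicity two and simple singularities. In this
paper we give an exact answer for all singularities, and in fact for
all zero--dimensional schemes, as soon as the degree exceeds an almost
linear function of the multiplicity.

We say that a zero--dimensional scheme $Z\subset\P^2$ has \emph{maximal
rank in degree $d$} when restriction
$H^0(\O_{\P^2}(d))\to H^0(\O_Z(d))$ is injective or surjective. It has
\emph{multiplicity at most $m$} when, at each of its points, it lies on
a germ of curve of multiplicity at most $m$. This bounds neither the
number of components nor their lengths. The embeddings of $Z$ in the
plane form an irreducible family, so we may speak of a \emph{general
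copy} of $Z$.

In theorem \ref{main} we prove that a general copy of any scheme of
multiplicity at most $m$, where $m\ge2$, has maximal rank in every degree
$$ d\ \ge\ 900\,m\sqrt{\log_2 m}\,. $$
The same holds, with another constant, on every polarized smooth
projective surface. In the plane one may also add an ordinary point of
arbitrary multiplicity $M$, provided that $d\ge M+144\,m^2$. The
closest earlier results are the following.
\begin{itemize}
\item In \cite[4.8]{tac}, J.~Ro\'e proves maximal rank for general
unions of certain unibranched cluster schemes in which all points but
one have multiplicity at most $2$. If the remaining point has
multiplicity $M$, about $M^2/4$ simple points are required. We replace
$2$ by any $m$, allow arbitrary branching and satellite points, and
require no simple points.
\item In \cite{two} he obtains maximal rank for singularity schemes of
multiplicity two and for many schemes contained in a double curve. In
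\cite{ade} he treats unions of singularity schemes of types $A$, $D$,
$E$ in degrees $d>28$. Our theorem applies to every singularity type,
and also to ideals which are not complete.
\item J.~Alexander and A.~Hirschowitz \cite{ah} prove maximal rank for
distinct points of bounded multiplicity in sufficiently large degree,
and \cite{ade} proves it for $4m^2$ or more distinct points of equal
multiplicity $m$. We extend the first result, on surfaces, to arbitrary
schemes, with a bound which is explicit in the plane.
\item G.-M.~Greuel, C.~Lossen and E.~Shustin \cite{gls}, and later
Shustin \cite{shu}, prove $H^1$--vanishing for general schemes of
arbitrary type whose length is at most a fraction of $\binom{d+2}2$.
Under our hypothesis on the multiplicity we reach $\binom{d+2}2$
itself, which is optimal.
\end{itemize}
For the schemes they cover, \cite{tac}, \cite{two} and \cite{ade} reach
much lower degrees than we do, and \cite{tac} allows points infinitely
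near to the $M$-fold point. The Harbourne--Hirschowitz conjecture leads
one to expect a bound linear in $m$, and no bound of smaller order is
possible. We have not been able to remove the factor $\sqrt{\log_2m}$.

As in \cite{tac} and \cite{two}, we specialize the scheme to one
supported at a single point. Most of the work, however, is done on the
linear system. We filter it by the order of vanishing along a curve,
and let the curve become singular. This idea is taken from OpenAI's
proof of Nagata's conjecture \cite{oai} (see also \cite{tev}), where a
cubic acquires a node. Here a hyperelliptic curve acquires many nodes at
different speeds, and each node leaves behind a condition which can be
moved independently of the others. We use these conditions one at a
time, in a reduction of diagrams of monomials similar to that of
M.~Dumnicki and W.~Jarnicki \cite{dj}. About $\log_2m$ of them serve to
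halve, again and again, the discrepancy between the scheme and the
linear system, and a comparable number remove what is left.

As an application, corollary \ref{curves} gives irreducible curves with
prescribed singularities of arbitrary types, under a condition of the
same kind as the one found in \cite[4.12]{tac} for tacnodes and cusps.

\section{Preliminaries}

We work over an algebraically closed field $\kk$ of characteristic
zero, and put $K=\kk((t))$. A finite $\kk$--algebra $A$ is
\emph{planar of multiplicity at most $m$} if it is a product of
algebras $\kk[[x,y]]/I$ with $I\not\subset(x,y)^{m+1}$.

Let $S$ be a smooth irreducible surface and $A$ a planar algebra. The
morphisms $\Spec A\to S$ form an irreducible variety. Indeed, if $A$ is
local they form a bundle over $S$ with fiber $\M_A\oplus\M_A$, and in
general one takes a product of such bundles. The embeddings form a
nonempty open subset.

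Let $V$ be a finite dimensional space of sections of a line bundle on
$S$. We denote by $\rk(V,A)$ the largest rank of the restriction of $V$
along a morphism $\Spec A\to S$. By semicontinuity this rank is
attained by a general embedding, and it is at least the rank obtained
from any morphism defined over $K$. If $V\subset\kk[x,y]$, then
$\rk(V,A)$ is the largest rank of the maps $f\mapsto f(\xi,\eta)$ with
$\xi,\eta\in A$.

To a finite sequence of integers $\mu=(\mu_0,\mu_1,\dots)$ we associate
the space
$$V(\mu)=\langle\, x^iy^j \mid 0\le i<\mu_j\,\rangle\subset\kk[x,y]\,.$$
We write $\mu^\downarrow$ for the nonincreasing rearrangement of $\mu$.
To a partition $\lambda=(\lambda_0\ge\lambda_1\ge\cdots)$, completed
with zeros, we associate the algebra
$$A(\lambda)=\kk[x,y]/(x^{\lambda_j}y^j)_{j\ge0}\,,$$
whose dimension is $|\lambda|=\sum\lambda_j$. The next lemma combines
two familiar specializations (cf. \cite{hir}, \cite{two}).

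\begin{Lem}\label{monomial}
Let $V\subset\kk[x,y]$ have dimension $N$. Suppose that
$\rk(V,A(\lambda))=N$ for every partition $\lambda$ of $N$ with at most
$m$ parts. Then $\rk(V,A)=\min(N,\dim A)$ for every planar algebra $A$
of multiplicity at most $m$.
\end{Lem}

\begin{proof}
Suppose a finite free $\kk[t]$--algebra has fiber $A_0$ at $t=0$ and
all other fibers isomorphic to $A$. Lifting $\xi,\eta\in A_0$ to it, we
see that $\rk(V,A)\ge\rk(V,A_0)$. We use this twice.

For each local factor $\kk[[x,y]]/I$ of $A$, choose coordinates so that
$f(0,y)$ has order at most $m$ for some $f\in I$. Choose $w>m$ with
$(x,y)^w\subset I$, and give $x,y$ the weights $w,1$. Monomials of
degree less than $w$ have distinct weights, so the ideal of lowest
weight forms of $I$ is monomial. It contains $y^m$, and it is a flat
limit of rescalings of $I$. So $A$ specializes to a product
$\prod_rA(\lambda^r)$, where each $\lambda^r$ has at most $m$ parts.

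Next take distinct $b_r\in\kk$. The polynomials
$y^j\prod_r(x-tb_r)^{\lambda^r_j}$, $j\ge0$, define a finite free
$\kk[t]$--algebra which specializes this product to $A(\lambda)$, with
$\lambda=\sum_r\lambda^r$.

If $|\lambda|\le N$, increase $\lambda_0$ to get a partition $\lambda'$
of $N$. Then $V$ maps onto $A(\lambda')$, hence onto its quotient
$A(\lambda)$. If $|\lambda|>N$, choose a partition $\lambda'$ of $N$
contained in $\lambda$. Lifting a suitable pair $\xi,\eta$ from
$A(\lambda')$ to $A(\lambda)$ gives an injection $V\to A(\lambda)$.
\end{proof}

We shall also need the theorem of Gale and Ryser \cite{gal},
\cite{rys}. Let $\mu_0\ge\dots\ge\mu_{H-1}\ge0$ and
$w_1,\dots,w_G\in[0,H]$ be integers, and put $R_j=\#\{i\mid j<w_i\}$.
There is a matrix of zeros and ones with row sums $\mu_j$ and column
sums $w_i$ if and only if $\sum_{j<q}\mu_j\le\sum_{j<q}R_j$ for all
$q\le H$, with equality for $q=H$.

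\section{Specializing linear systems}

Throughout this section $A$ is a planar algebra. The first two lemmas
replace a complete linear system by a space of monomials.

\begin{Lem}\label{flag}
Let $\Gamma$ be an integral curve on a smooth projective surface, $L$ a
divisor, and $n_j=h^0(L-j\Gamma)-h^0(L-(j+1)\Gamma)$. Then
$\rk(H^0(L),A)\ge\rk(V(\n),A)$, where $\n=(n_0,n_1,\dots)$.
\end{Lem}

\begin{proof}
The restriction of $H^0(L-j\Gamma)$ to $\Gamma$ has dimension $n_j$.
In characteristic zero, its vanishing orders at a general point of
$\Gamma$ are $0,\dots,n_j-1$. Take local parameters $x,y$ at such a
point with $\Gamma=\{y=0\}$, and trivialize $L$ there. Then $H^0(L)$
has a basis $f_{ij}$, $0\le i<n_j$, with
$f_{ij}\equiv x^iy^j$ modulo $(x^{i+1}y^j,y^{j+1})$. For $w>\max n_j$
and $\xi,\eta\in A$ we have, in $A[[t]]$,
$$f_{ij}(t\xi,t^w\eta)=t^{i+wj}\bigl(\xi^i\eta^j+O(t)\bigr)\,.$$
So the rank over $K$ of these elements is at least the rank over $\kk$
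of the $\xi^i\eta^j$.
\end{proof}

\begin{Lem}\label{trim}
Let $n_0,\dots,n_{r+1}\ge0$ satisfy $n_j-n_{j+1}\ge n_r+n_{r+1}$ for
$j<r$. Then
$$\rk(V(n_0,\dots,n_{r+1}),A)\ge
  \rk(V(n_0,\dots,n_{r-1},n_r+n_{r+1}),A)\,.$$
\end{Lem}

\begin{proof}
The automorphism $y\mapsto y+x^{n_r}/t$ of the plane preserves
$V'=V(n_0,\dots,n_r)$. For $2\le l\le r+1$ we have
$n_{r+1-l}\ge ln_r+n_{r+1}$. So for $i<n_{r+1}$ the image of
$tx^iy^{r+1}$ is congruent to $tx^iy^{r+1}+(r+1)x^{i+n_r}y^r$ modulo
$V'$. Now let $t$ tend to $0$.
\end{proof}

Fix a positive integer $H$. Given distinct points
$p_0,\dots,p_g\in\P^1$ and integers $k_{ij}\ge0$, for $0\le i\le g$ and
$0\le j<H$, we put
$$W(k,p)=\bigoplus_{j<H}H^0\Bigl(\O_{\P^1}\Bigl(\sum_ik_{ij}p_i\Bigr)\Bigr)\,y^j\,.$$
This is a space of regular functions on
$(\P^1\setminus\{p_0,\dots,p_g\})\times\A^1$. Such spaces arise when a
hyperelliptic curve breaks into two rational curves.

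\begin{Pro}\label{nodes}
Let $g\ge1$, and let $n_0,\dots,n_{2H-1}\ge0$ satisfy
$n_j-n_{j+1}\ge g$ for $j<2H-1$. Let $\ell_1,\dots,\ell_g$ be positive
real numbers and $k_{ij}\ge0$ integers such that, for $1\le i,i'\le g$
and $0\le j<H$,
\begin{equation}\label{speeds}
\sum_{i=1}^gk_{ij}=n_{2j+1}\,,\qquad k_{ij}\,\ell_i<(k_{i'j}+1)\,\ell_{i'}\,.
\end{equation}
Put $k_{0j}=n_{2j}-1$. Then $\rk(V(\n),A)\ge\rk(W(k,p),A)$ for all
distinct $p_0,\dots,p_g\in\P^1$.
\end{Pro}

\begin{proof}
We may assume that $p_0=\infty$. The inequalities in \eqref{speeds} are
open and homogeneous, so we may also assume that the $\ell_i$ are
integers. Put $\Pi=\prod_{i\ge1}(x-p_i)$, $B=\kk[x,1/\Pi]$ and
$$P=\prod_{i\ge1}\bigl((x-p_i)^2-4t^{\ell_i}\bigr)\,,\qquad
\omega=\Pi\,\prod_{i\ge1}\Bigl(1-\frac{4t^{\ell_i}}{(x-p_i)^2}\Bigr)^{1/2}\in B[[t]]\,,$$
so that $\omega^2=P$. Consider the $K$--vector space
$$E_j=\{\alpha+\omega\beta\mid\alpha,\beta\in K[x],\
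\deg\alpha<n_{2j},\ \deg\beta<n_{2j+1}\}\subset B((t))\,.$$
It has dimension $n_{2j}+n_{2j+1}$, because $P$ is not a square in
$K(x)$. As $K$ is complete, $E_j\cap B[[t]]$ is a lattice in $E_j$, and
its reduction $\bar E_j\subset B$ modulo $t$ has the same dimension. We
claim that
\begin{equation}\label{limit}
\bar E_j=H^0\Bigl(\O_{\P^1}\Bigl(\sum_{i\ge0}k_{ij}p_i\Bigr)\Bigr)\,.
\end{equation}
The dimensions agree, so it suffices to bound the poles of the
reduction $\bar f$ of an element
$f=\alpha+\omega\beta\in E_j\cap B[[t]]$. The coefficients of $\omega$
have poles of order at most $g$ at infinity, and $n_{2j+1}+g\le n_{2j}$.
So the pole of $\bar f$ at infinity has order at most $k_{0j}$. For the
other poles we may assume $\beta\neq0$, and write $\beta=t^{-T}\beta_0$
with $\beta_0\in\kk[[t]][x]$ and $\bar\beta_0\ne0$. Let $e_i$ be the
order of $\bar\beta_0$ at $p_i$.

Fix $i\ge1$, put $u=x-p_i$, and work in $\kk((u))((t))$. Let $z,z'$ be
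defined by $z+z'=u$, $zz'=t^{\ell_i}$ and $z\equiv u \pmod t$. Then
$z^{-1}\in u^{-1}\kk[u^{-1}][[t]]$, and $\omega=(z-z')\phi$ for a unit
$\phi\in\kk[[u,t]]$. For $r\ge1$, the quotient $(z^r-z'^r)/(z-z')$ is a
polynomial in $u$ and $t$ which is congruent to $u^{r-1}$ modulo $t$,
and these polynomials tend to zero in $\kk[[u,t]]$. Hence
$$\phi\beta_0=\sum_{r\ge1}b_r\,\frac{z^r-z'^r}{z-z'}$$
with $b_r\in\kk[[t]]$, and $b_{e_i+1}$ is a unit. It follows that
$$f=\alpha+t^{-T}\sum_{r\ge1}b_r(z^r+z'^r)-2\sum_{r\ge1}b_r\,t^{r\ell_i-T}z^{-r}\,.$$
The first two terms involve only nonnegative powers of $u$, and the
last one only negative powers. Since $f$ has no negative powers of $t$
and $z^{-r}\equiv u^{-r}\pmod t$, all the coefficients
$b_rt^{r\ell_i-T}$ belong to $\kk[[t]]$. This has two consequences.
Taking $r=e_i+1$ gives $T\le(e_i+1)\ell_i$. And $u^{-r}$ can occur in
$\bar f$ only if $r\ell_i\le T$.

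Now $\sum_{i\ge1} e_i<n_{2j+1}=\sum_{i\ge1}k_{ij}$, so
$e_i+1\le k_{ij}$ for some $i$. Therefore
$T\le k_{ij}\ell_i<(k_{i'j}+1)\ell_{i'}$ for every $i'\ge1$, and the
pole of $\bar f$ at $p_{i'}$ has order at most $k_{i'j}$. This proves
\eqref{limit}.

Choose a basis of each lattice $E_j\cap B[[t]]$. Let $\xi,\zeta\in A$
with $\Pi(\xi)$ invertible, and for a large integer $w$ put
$$\eta=\omega(\xi)\bigl(1+t^w\zeta/P(\xi)\bigr)^{1/2}\in A[[t]]\,.$$
If $f=\alpha+\omega\beta$ belongs to the chosen basis of $E_j$, then
$(y^2-P)^j(\alpha+y\beta)$ lies in $V(\n)\otimes K$, because
$\deg P=2g\le n_l-n_{l+2}$. Its value at $(\xi,\eta)$ is
$t^{wj}\bigl(\zeta^j\bar f(\xi)+O(t)\bigr)$. By \eqref{limit}, the rank
of $V(\n)$ at $(\xi,\eta)$ is at least that of $W(k,p)$ at
$(\xi,\zeta)$.
\end{proof}

We next turn the points $p_i$ into movable conditions. For $p,b\in\kk$
and $\nu\in\Z_{\ge0}^H$ let
$$\Lambda(\nu;p,b)=\bigoplus_{j<H}(x-p)^{\nu_j}(y-b)^j\,\kk[x]\,.$$
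It has finite codimension among the polynomials of degree less than $H$
in $y$. For $\mu\in\Z^H$ and $\nu_1,\dots,\nu_r\in\Z^H_{\ge0}$, we
define
$$h(\mu;\nu_1,\dots,\nu_r)=\min\ \dim\Bigl(V(\mu)\cap\bigcap_i\Lambda(\nu_i;p_i,b_i)\Bigr)\,,$$
the minimum being taken over distinct $p_i\in\kk$ and arbitrary
$b_i\in\kk$.

\begin{Lem}\label{moves}
The following inequalities hold.
\begin{enumerate}
\item $h(\mu;\nu_1,\dots,\nu_r)\le h(\mu-\nu_1;\nu_2,\dots,\nu_r)$.
\item $h(\mu;\nu_1,\dots,\nu_r)\le h(\mu^\downarrow;\nu_1,\dots,\nu_r)$.
\end{enumerate}
\end{Lem}

\begin{proof}
1. Take $p_1=1/t$ and $b_1=0$. Then
$V(\mu)\cap\Lambda(\nu_1;p_1,0)$ consists of the polynomials
$\sum(1-tx)^{\nu_{1j}}F_j(x)y^j$ with $\sum F_jy^j\in V(\mu-\nu_1)$.
It tends to $V(\mu-\nu_1)$ when $t$ tends to $0$. Keep the other
conditions fixed and apply semicontinuity.

2. Translating all the $b_i$ by the same amount is equivalent to
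translating $V(\mu)$. So it suffices to see that the image of $V(\mu)$
under $y\mapsto y+1/t$ tends to $V(\mu^\downarrow)$. This image is
$\bigoplus_ix^iU_i$, where $U_i=\langle(1+ty)^j\mid\mu_j>i\rangle$. The
square matrix with entries $\binom jl$, for $\mu_j>i$ and
$0\le l<\dim U_i$, is invertible by Vandermonde's formula. So $U_i$ has
a basis of the form $y^l+O(t)$, $0\le l<\dim U_i$, as required.
\end{proof}

We say that a list $\nu_1,\dots,\nu_r\in\Z^H$ \emph{levels} a sequence
$\epsilon\in\Z^H$ if the recursion
$$\mu^0=\epsilon+\nu_1+\dots+\nu_r\,,\qquad
  \mu^{l}=(\mu^{l-1}-\nu_l)^\downarrow$$
ends with $\mu^r=0$. This property does not change when a constant
sequence is added to one of the $\nu_l$.

\begin{Pro}\label{link}
Let the integers $k_{ij}\ge0$ be nonincreasing in $j$, put
$v_j=1+\sum_ik_{ij}$, and let $\lambda$ be a partition with at most $H$
parts. Suppose that there are distinct indices $i_1,\dots,i_r$ such
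that the sequences $(H-1-j-k_{i_l,j})_{j<H}$, $l=1,\dots,r$, level
$v-\lambda$. Then $\rk(W(k,p),A(\lambda))=\dim W(k,p)$ for some choice
of distinct points $p_i$.
\end{Pro}

\begin{proof}
Let $\rho_i=1$ if $i\in\{i_1,\dots,i_r\}$ and $\rho_i=0$ otherwise. For
a large integer $\tau$ put
$$\nu_{ij}=\tau+\rho_i(H-1-j)-k_{ij}\ge0\,,\qquad
  \mu=v-\lambda+\sum_i\nu_i\,.$$
Apply part 1 of lemma \ref{moves} to the indices with $\rho_i=0$, and
then parts 1 and 2 to each of $i_1,\dots,i_r$ in turn. By hypothesis we
arrive at $V(0)=0$. So there are distinct $p_i\in\kk$ and elements
$b_i\in\kk$ with
\begin{equation}\label{empty}
V(\mu)\cap\bigcap_i\Lambda(\nu_i;p_i,b_i)=0\,.
\end{equation}
Put $\Pi=\prod(x-p_i)$ and $Q=\prod(x-p_i)^{\rho_i}$. Choose
$\gamma\in\kk[x]$ with $\deg\gamma<\deg Q$ and $\gamma(p_i)=-b_i$
whenever $\rho_i=1$. Then $1/x$ and $y-\gamma/Q$ are local parameters
at $(\infty,0)\in\P^1\times\A^1$, and we use them to embed
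$\Spec A(\lambda)$.

Suppose that $f=\sum f_j(x)y^j\in W(k,p)$ vanishes on this scheme. This
means that $f=\sum\tilde f_j(x)(y-\gamma/Q)^j$, where $\tilde f_j$
vanishes to order at least $\lambda_j$ at infinity. Consider
\begin{align*}
F=\Pi^\tau Q^{H-1}f\Bigl(x,\frac{y+\gamma}Q\Bigr)
 &=\sum_j\Pi^\tau Q^{H-1-j}f_j\cdot(y+\gamma)^j\\
 &=\sum_j\Pi^\tau Q^{H-1-j}\tilde f_j\cdot y^j\,.
\end{align*}
In the first sum, the coefficient of $(y+\gamma)^j$ is a polynomial
divisible by $(x-p_i)^{\nu_{ij}}$. Moreover $y+\gamma\equiv y-b_i$
modulo $(x-p_i)^{\rho_i}$, and $\nu_{ij}+\rho_i(j-l)\ge\nu_{il}$ for
$l\le j$, because $k_{ij}\le k_{il}$. By the binomial formula,
$F\in\Lambda(\nu_i;p_i,b_i)$ for all $i$. In the second sum, the
coefficient of $y^j$ has degree at most
$\sum_i(\nu_{ij}+k_{ij})-\lambda_j=\mu_j-1$, so $F\in V(\mu)$. Now
\eqref{empty} gives $F=0$, and hence $f=0$.
\end{proof}

\section{Maximal rank and singular plane curves}

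Two numerical lemmas will allow us to apply propositions \ref{nodes}
and \ref{link}. For both of them we fix integers $m\ge2$ and $H\ge3m$,
and put
$$s=\lceil\log_2H\rceil\,,\qquad G=12s+4\,,\qquad g=2s+G+1=14s+5\,.$$
We assume that $\n=(n_0,\dots,n_{2H-1})$ and the integers $a,c$ satisfy
\begin{equation}\label{shape}
g\le c\le a\,,\qquad 0\le n_{2H-1}\le a\,,\qquad
n_{2H-1-l}=c+la\quad(1\le l\le 2H-1)\,.
\end{equation}
For $0\le j<H$ we abbreviate $J=H-1-j$. Thus $n_{2j+1}=c+2aJ$ when
$J\ge1$.

\begin{Lem}\label{choice}
There are $\ell_i$ and $k_{ij}$ satisfying \eqref{speeds}, with
$k_{ij}$ nonincreasing in $j$, such that the integers
$\nu_{ij}=J-k_{ij}$ have the following properties.
\begin{enumerate}
\item If $1\le i\le s$, then $-1\le\nu_{ij}-2^{-i}J\le2$.
\item If $1\le i\le G$, there is an integer $w_i\in[H/4,3H/4]$ such
that $\nu_{s+i,j}=1$ for $j<w_i$ and $\nu_{s+i,j}=0$ for $j\ge w_i$.
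\end{enumerate}
\end{Lem}

\begin{proof}
Given positive numbers $\ell_i$ which are linearly independent over
$\mathbb Q$, list all their positive integer multiples in increasing
order. Let $k_{ij}$ be the number of multiples of $\ell_i$ among the
first $n_{2j+1}$ terms of the list. Then \eqref{speeds} holds and
$k_{ij}$ is nonincreasing in $j$. It remains to choose the $\ell_i$.

Take irrational numbers $\varepsilon$ and $\delta$ with
$$0<\varepsilon<2^{-s}/H\,,\qquad 2c+2s+G<\delta H<2c+2s+G+1\,,$$
and put $\sigma_i=1-2^{-i}+\varepsilon$. Then
$\lfloor\sigma_iq\rfloor=\lfloor(1-2^{-i})q\rfloor$ for $i\le s$ and
integers $0\le q\le H$. To begin with, let $1/\ell_1,\dots,1/\ell_g$ be
$$\sigma_1,\dots,\sigma_s,\quad\underbrace{1,\dots,1}_{G},\quad
1-\sigma_1,\dots,1-\sigma_s,\quad 2a-s-G+\delta\,.$$
No multiple of the irrational $\ell_i$ is an integer, and the number of
these multiples below a positive integer $q$ is
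$$s(q-1)+(2a-s-G)q+\lfloor\delta q\rfloor\,.$$
Now perturb the $\ell_i$ so that they become linearly independent and
$\ell_{s+1}<\dots<\ell_{s+G}$. If the perturbation is small enough,
then for $1\le q\le H$ the terms $q\ell_{s+1},\dots,q\ell_{s+G}$ are
consecutive in the list, and the multiples of the other $\ell_i$ which
precede them are those just counted. So $q\ell_{s+i}$ occupies the
position
$$r_i(q)=2aq-s-G+i+\lfloor\delta q\rfloor\,.$$

Since $s+G\le a$ and $c\le a$, we have $r_i(J+1)>2aJ+a\ge n_{2j+1}$.
For $J\ge2$ we also have
$$r_i(J-1)\le2aJ-2a+2c+s+G\le n_{2j+1}\,.$$
For $i\le s$ these bounds give
$\lfloor\sigma_i(J-1)\rfloor\le k_{ij}\le\lfloor\sigma_i(J+1)\rfloor$
when $J\ge1$, and $k_{ij}=0$ when $J=0$. Part 1 follows.

They also give $\nu_{s+i,j}\in\{0,1\}$ for $1\le i\le G$. The value $1$
occurs exactly when $J\ge1$ and $r_i(J)>c+2aJ$, that is, when
$$J\ge\theta_i:=(c+s+G+1-i)/\delta\,.$$
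As $G\le c$, the choice of $\delta$ gives $H/3\le\theta_i\le2H/3$. So
$w_i=H-\lceil\theta_i\rceil$ lies between $\lfloor H/3\rfloor$ and
$2H/3$. Finally, $\lfloor H/3\rfloor\ge H/4$ because $H\ge6$.
\end{proof}

\begin{Lem}\label{level}
Let $v_j=n_{2j}+n_{2j+1}$, and let $\lambda$ be a partition of
$N=\sum v_j$ with at most $m$ parts. Then the list consisting of
$\lambda_0$ copies of $\Delta=(H-1,\dots,1,0)$, followed by the
sequences $\nu_1,\dots,\nu_{s+G}$ of lemma \ref{choice}, levels
$v-\lambda$.
\end{Lem}

\begin{proof}
For $0\le i\le s$ put $R^i=\nu_{i+1}+\dots+\nu_{s+G}$. The sequence
$v+R^i$ is nonincreasing, since $v_j-v_{j+1}\ge3a$ and
$R^i_{j+1}-R^i_j\le3s$. Let $\mu$ be the sequence reached by the
recursion after $\lambda_0+i$ steps. It is nonincreasing and has the
same sum as $R^i$. We shall prove that there is an integer $n$,
$1\le n\le H$, such that
\begin{equation}\tag{$*_i$}
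\begin{aligned}
\mu_j-\mu_{j'}&\le2^{-i}(j'-j)+3i &&\text{for } j<j'<n\,,\\
\mu_j&=v_j+R^i_j &&\text{for } j\ge n\,.
\end{aligned}
\end{equation}

\emph{The first $\lambda_0$ steps.} The initial sequence
$v+R^0-\lambda+\lambda_0\Delta$ is nonincreasing. Call $q$, $0<q<H$, a
\emph{break} of a nonincreasing sequence if its entries of indices
$q-1$ and $q$ differ by at least $2$. If $\mu'$ is nonincreasing, then
$X=\mu'-\Delta$ satisfies $X_{j+1}\le X_j+1$. Suppose that $q$ is a
break of $X^\downarrow$. Then none of the $H-q$ smallest entries of $X$
can be immediately followed by one of the $q$ largest. So the $q$
largest entries come first, the rearrangement moves no entry across
$q$, and $q$ was already a break of $\mu'$.

Let now $q$ be a break of the sequence $\mu$ reached after $\lambda_0$
steps. By the above, no entry has ever crossed $q$, so
$\sum_{j<q}\mu_j=\sum_{j<q}(v_j+R^0_j-\lambda_j)$. The mean of
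$\mu_0,\dots,\mu_{q-1}$ is at least the mean of $\mu$, which is that of
$R^0$. If $q<m$, the mean of $\lambda_0,\dots,\lambda_{q-1}$ is at
least $N/m$, and we get
$$\frac Nm\le v_0+\max R^0-\min R^0\le(4H-1)a+H+3s+G\le(4H+1)a+H\,.$$
But $N\ge H(2H-1)a$ and $H\ge3m$ give $N/m\ge(6H-3)a$, a contradiction.
So $q\ge m$. The entries of index $j\ge q$ were therefore initially
those of $v+R^0+\lambda_0\Delta$, and they have stayed in nonincreasing
order at every step. Hence $\mu_j=v_j+R^0_j$ for $j\ge q$. Taking for
$n$ the first break of $\mu$, or $n=H$ if there is none, we obtain
$(*_0)$.

\emph{The next $s$ steps.} Suppose that $\mu$ and $n$ satisfy
$(*_{i-1})$, and put $X=\mu-\nu_i$. By lemma \ref{choice},
$\nu_{ij}-\nu_{ij'}$ differs from $2^{-i}(j'-j)$ by at most $3$. Using
first that $\mu$ is nonincreasing, and then $(*_{i-1})$, we get
\begin{align}
X_{j'}-X_j&\le2^{-i}(j'-j)+3i&&\text{for } j<j'<H\,,\label{up}\\
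X_j-X_{j'}&\le2^{-i}(j'-j)+3i&&\text{for } j<j'<n\,.\label{down}
\end{align}
For $j\ge n$ the entries $X_j=v_j+R^i_j$ are nonincreasing. Let $n'$ be
the first index $\ge n$ with $X_{n'}\le\min_{j<n}X_j$, or $n'=H$ if
there is none. The rearrangement of $X$ only permutes its first $n'$
entries, and the least of these has an index less than $n$.

Let $j<j'<n'$ with $X^\downarrow_j>X^\downarrow_{j'}$. Call an index
$l<n'$ \emph{high} if $X_l\ge X^\downarrow_j$ and \emph{low} if
$X_l\le X^\downarrow_{j'}$. At most $j'-j-1$ indices are neither. If
some high index comes after a low one, there is such a pair at distance
at most $j'-j$, and we apply \eqref{up} to it. Otherwise the last high
index and the first low index are at distance at most $j'-j$, both are
less than $n$, and we apply \eqref{down}. In either case
$X^\downarrow_j-X^\downarrow_{j'}\le2^{-i}(j'-j)+3i$. So $X^\downarrow$
and $n'$ satisfy $(*_i)$.

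\emph{The last $G$ steps.} Let $\mu$ and $n$ satisfy $(*_s)$, and put
$R=R^s$, so that $R_j=\#\{i\mid j<w_i\}\le G$. All $v_j$ exceed $G$. If
$n<H$, all $\mu_j$ would exceed $G$ too, which is impossible because
$\sum\mu_j=\sum R_j$. So $n=H$, and any two entries of $\mu$ differ by
at most $1+3s=G/4$. For $0<q<H$, since $H/4\le w_i\le3H/4$,
\begin{align*}
\sum_{j<q\le j'}(\mu_j-\mu_{j'})&\le\frac G4\,q(H-q)\\
&\le\sum_{i=1}^G\min(q,w_i)\min(H-q,H-w_i)=\sum_{j<q\le j'}(R_j-R_{j'})\,.
\end{align*}
As the total sums agree, this says that
$\sum_{j<q}\mu_j\le\sum_{j<q}R_j$. In particular
$\mu_{H-1}\ge R_{H-1}\ge0$. By the Gale--Ryser theorem there is a
matrix of zeros and ones with row sums $\mu_j$ and column sums
$w_1,\dots,w_G$.

We may assume that the ones of the first column lie in the first $w_1$
rows. Indeed, if this column has entries $0,1$ in rows $j<j'$, then
some other column has entries $1,0$ there, because $\mu_j\ge\mu_{j'}$,
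and we can switch the four entries. Deleting the first column and
reordering the rows gives a matrix with row sums
$(\mu-\nu_{s+1})^\downarrow$ and column sums $w_2,\dots,w_G$. After $G$
such steps we reach the zero sequence.
\end{proof}

We can now give a criterion for maximal rank on any surface.

\begin{Pro}\label{criterion}
Let $\Gamma$ be an integral curve on a smooth projective surface $S$,
$U$ a divisor, and $m\ge2$, $H\ge3m$ integers. Suppose that
\begin{enumerate}
\item $h^0(U+l\Gamma)=\chi(U+l\Gamma)$ for $1\le l\le2H$, and
      $h^0(U-\Gamma)=0$;
\item $h^0(U+\Gamma)+|\chi(U)-h^0(U)|\le\Gamma^2$;
\item $\chi(U+\Gamma)-\chi(U)\ge14\lceil\log_2H\rceil+5$.
\end{enumerate}
Let $L=U+2H\Gamma$. Then $\rk(H^0(L),A)=\min(h^0(L),\dim A)$ for every
planar algebra $A$ of multiplicity at most $m$.
\end{Pro}

\begin{proof}
Put $a=\Gamma^2$, $c=\chi(U+\Gamma)-\chi(U)$ and
$\kappa=\chi(U)-h^0(U)$. By Riemann--Roch, the sequence of lemma
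\ref{flag} is
$$c+(2H-1)a,\ \dots,\ c+2a,\ c+a,\ c+\kappa,\ h^0(U)\,.$$
Its last two terms add up to $h^0(U+\Gamma)\le a-|\kappa|$. This shows
that $c\le a$ and that lemma \ref{trim} applies. So
$\rk(H^0(L),A)\ge\rk(V(\n),A)$ for a sequence $\n$ which satisfies
\eqref{shape} and has sum $N=h^0(L)$.

By lemma \ref{monomial}, it is enough to prove that
$\rk(V(\n),A(\lambda))=N$ for every partition $\lambda$ of $N$ with at
most $m$ parts. Take $\ell_i$ and $k_{ij}$ as in lemma \ref{choice},
and put $k_{0j}=n_{2j}-1$, so that
$1+\sum_ik_{ij}=n_{2j}+n_{2j+1}$. Add $\lambda_0$ new indices $i$ with
$k_{ij}=0$. They do not change $W(k,p)$, and for each of them the
sequence $(H-1-j-k_{ij})_j$ is $\Delta$. By lemma \ref{level} and
proposition \ref{link}, $\rk(W(k,p),A(\lambda))=N$ for suitable points
$p_i$. As $n_j-n_{j+1}\ge c\ge g$, proposition \ref{nodes} gives
$\rk(V(\n),A(\lambda))=N$.
\end{proof}

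\begin{Teo}\label{main}
Let $m\ge2$, and let $Z\subset\P^2$ be a zero--dimensional scheme of
multiplicity at most $m$.
\begin{enumerate}
\item A general copy of $Z$ has maximal rank in every degree
$d\ge900\,m\sqrt{\log_2m}$.
\item For any $M\ge0$, the union of an ordinary $M$-fold point and a
general copy of $Z$ has maximal rank in every degree
$d\ge M+144\,m^2$.
\item Let $D$ be an ample divisor on a smooth projective surface $S$.
There is a constant $C$, depending only on $S$ and $D$, such that for
$d\ge C\,m\sqrt{\log_2m}$ and a general embedding of $Z$ in $S$, the
map $H^0(\O_S(dD))\to H^0(\O_Z(dD))$ is injective or surjective.
\end{enumerate}
\end{Teo}

\begin{proof}
In large degree the restriction map is surjective for every embedding
of $Z$, so we may treat one degree at a time.

1. Put $e_0=\lfloor d/(72m)\rfloor$ and $\theta=(d+1)/(24e_0)$. Then
$e_0\ge12$, $e_0\ge11\sqrt{\log_2m}$ and $3m<\theta\le13m/4$. By
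Dirichlet's approximation theorem there are integers $q\in\{1,2,3,4\}$
and $H$ with $|q\theta-H|\le1/5$. Then $3m\le H\le13m$, and the integer
$e=12e_0/q$ satisfies
$$d+1=2He+u\,,\qquad|u|\le\frac{2e}5\,,\qquad e\ge36\,,\qquad
  e\ge33\sqrt{\log_2m}\,.$$
We apply proposition \ref{criterion} with $\Gamma$ a smooth curve of
degree $e$ and $U$ of degree $u-1$. Its first condition is clear. We
have $\chi(U)=u(u+1)/2$ and $h^0(U+Γ)=(e+u)(e+u+1)/2$. If $u\ge0$, then
$\chi(U)=h^0(U)$ and $h^0(U+\Gamma)\le0.98\,e^2+0.7\,e\le e^2$. If
$u<0$, the left hand side of the second condition is at most
$e^2/2+u^2/2\le e^2$. Finally
$\lceil\log_2H\rceil\le\log_2m+5\le6\log_2m$, so
$$\chi(U+\Gamma)-\chi(U)=\frac{e(e+1)}2+eu\ge\frac{e^2}{10}
\ge108\log_2m\ge14\lceil\log_2H\rceil+5\,.$$

2. The $M$-fold point imposes independent conditions, so it suffices to
apply proposition \ref{criterion} on the blowing-up of that point.
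Write $[\alpha,\beta]$ for the class of the curves of degree
$\alpha+\beta$ with multiplicity $\beta$. Its Euler characteristic is
$(\alpha+1)(\alpha+2\beta+2)/2$. This equals $h^0$ when
$\alpha,\beta\ge0$, whereas $h^0=0$ when $\alpha<0$. Put
$$H=3m\,,\qquad\alpha=\Bigl\lfloor\frac{d-M}{2H}\Bigr\rfloor+1>8H\,,
\qquad\beta=\Bigl\lfloor\frac M{2H}\Bigr\rfloor\,,$$
and let $\Gamma$ be an integral curve of class $[\alpha,\beta]$. Then
$[d-M,M]=U+2H\Gamma$, where $U=[-u,w]$ with $1\le u\le2H$ and
$0\le w<2H$. The first condition holds, and the other two follow from
\begin{gather*}
h^0(U)=0\,,\qquad|\chi(U)|\le4H^2\,,\qquad
\Gamma^2=\alpha(\alpha+2\beta)\ge64H^2\,,\\
18H^2\le h^0(U+\Gamma)\le\frac{\alpha(\alpha+2\beta+4H)}2\le\frac34\,\Gamma^2\,.
\end{gather*}

3. Take $C\ge900$ and define $e$, $H$ and $u$ as in part 1. By
increasing $C$ we make $e/\sqrt{\log_2m}$ as large as we wish. Let
$\Gamma\in|eD|$ be smooth and irreducible, and put $U=(u-1)D$. The
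first condition follows from Serre vanishing. The difference
$|\chi(U)-h^0(U)|$ is bounded for $u\ge0$, and it is at most
$u^2D^2/2+O(e)$ for $u<0$. So the left hand side of the second
condition is at most $0.98\,e^2D^2+O(e)$, and that of the third is at
least $e^2D^2/10-O(e)$. The implied constants depend only on $S$ and
$D$. Hence both conditions hold when $C$ is large.
\end{proof}

If no curve of degree $d$ contains a scheme, then no curve of lower
degree does. Applying part 1 with $d=\lceil900\,m\sqrt{\log_2m}\,\rceil$
we therefore obtain a statement in which the degree does not appear.

\begin{Cor}
If $Z\subset\P^2$ has multiplicity at most $m$, where $m\ge2$, and
$\len Z\ge5\cdot10^5\,m^2\log_2m$, then a general copy of $Z$ has
maximal rank in all degrees.
\end{Cor}

Two $m$-fold points fail to have maximal rank in degree $2m-2$: they
lie on the $m$-fold line joining them, and they cut on that line a
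scheme of length $2m$. So the bound in part 1 of theorem \ref{main} is
optimal up to a factor $O(\sqrt{\log m})$. In our proof this factor
comes from the $s$ halving steps of lemma \ref{level}. They require a
number of nodes proportional to $\log m$, while only a number
proportional to $\Gamma^2$, that is, to $(d/m)^2$, is available. We do
not know whether a linear bound holds for all schemes.

We end with the application to singular curves. Let $T$ be an
equisingularity type, represented by the weighted cluster of singular
points of a germ of that type (see \cite{cas}). We denote by $\deg T$
the length of the corresponding cluster scheme, which is the sum of
$m_p(m_p+1)/2$ over the points $p$ of the cluster, $m_p$ being the
multiplicity of the germ at $p$.

\begin{Cor}\label{curves}
Let $T_1,\dots,T_r$ be equisingularity types of multiplicity at most
$m$, where $m\ge2$. If
$$d\ge900\,m\sqrt{\log_2m}+1\qquad\text{and}\qquad
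\sum_{i=1}^r\deg T_i\le\frac{d(d+1)}2\,,$$
then there is an irreducible plane curve of degree $d$ with exactly $r$
singular points, of types $T_1,\dots,T_r$.
\end{Cor}

\begin{proof}
Let $Z$ be a general copy of a disjoint union of cluster schemes of the
given types. Two embeddings of a local scheme in smooth surfaces differ
by an isomorphism of the complete local rings, so $Z$ is again a union
of cluster schemes of these types. By theorem \ref{main} it imposes
independent conditions on curves of degree $d-1$. By
\cite[4.9--4.11]{tac}, whenever the scheme of a consistent weighted
cluster other than a single $d$-fold point has this property, a general
curve of degree $d$ containing it is irreducible, goes sharply through
the cluster, and is smooth elsewhere. Such a curve has the required
singularities.
\end{proof}

\end{document}
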